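\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}
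\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[Differentially stable valuations and Bernstein--Sato polynomials]{Differentially stable valuations and the existence problem for Bernstein--Sato polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) be a normal complex affine variety. We prove that a nonzero function vanishing on a component of the locus where \(X\) is not of klt type has no Bernstein--Sato polynomial. So if all nonzero functions on \(X\) have Bernstein--Sato polynomials, then \(X\) is of klt type and has rational singularities. For normal surfaces this solves the existence problem: the polynomials always exist if and only if the singularities are quotient singularities.

The obstruction is a valuation which no differential operator decreases. We construct it without a grading, a \(\QQ\)-Gorenstein hypothesis, or finite generation of the anticanonical algebra. The proof turns an almost optimal anticanonical linear system into K\"ahler metrics with an upper Ricci bound, and then estimates jets using perturbed Hermitian--Einstein metrics.
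\end{abstract}

\maketitle

\section{Introduction}

Bernstein's theorem (\cite{Ber} 1972) attaches to every nonzero polynomial \(f\) a functional equation
\begin{equation}\label{BS}
P(s)f^{s+1}=b(s)f^s,\qquad 0\ne b(s)\in\CC[s],
\end{equation}
where \(P(s)\) is a differential operator depending polynomially on \(s\). The equation makes sense on any affine variety \(X=\Spec R\), with \(P(s)\in\DD(R)[s]\) and \(\DD(R)\) Grothendieck's ring of differential operators. If it has a solution, the monic \(b\) of least degree is the \emph{Bernstein--Sato polynomial} of \(f\). We call \(X\) \emph{admissible} if every nonzero \(f\in R\) has one. Smooth varieties are admissible, but singular ones need not be. This leads to the existence problem, for which we refer to the survey \cite{AJN}.

\begin{problem}\label{problem}
Which normal complex affine varieties are admissible?
\end{problem}

On the positive side, \`Alvarez Montaner, Huneke and N\'u\~nez-Betancourt \cite{AHN} proved that direct summands of polynomial rings are admissible. Further examples come from the theory of holonomic modules in \cite{AHJ}.

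The negative results go back to Bernstein, Gelfand and Gelfand (\cite{BGG} 1972). They showed that the cone over a smooth plane cubic has no differential operator of negative degree, and this rules out \eqref{BS} for homogeneous \(f\) of positive degree. The most general result of this kind that we know is due to Mallory \cite{Mal}: if a normal \(\QQ\)-Gorenstein graded ring, generated in degree one and with an isolated singularity, has an operator of negative degree, then it is klt. Within that class of rings, therefore, admissible implies klt.

We obtain this conclusion for all normal varieties. Recall that \(X\) is \emph{of klt type} if \((X,\Delta)\) is klt for some effective \(\QQ\)-divisor \(\Delta\). Let \(Z(X)\) be the closed set of points having no neighbourhood of klt type.

\begin{theorem}\label{main}
Let \(X=\Spec R\) be a normal complex affine variety, and let \(0\neq f\in R\) vanish on an irreducible component of \(Z(X)\). Then \(f\) has no Bernstein--Sato polynomial, and \(R_f\) is not a finitely generated \(\DD(R)\)-module.

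In particular, a normal admissible variety is of klt type, and so has rational singularities.
\end{theorem}

In dimension two this gives a complete answer to Problem~\ref{problem}.

\begin{theorem}\label{surfaces}
A normal complex affine surface is admissible if and only if it has at worst quotient singularities.
\end{theorem}

On the cubic cone, the obstruction to \eqref{BS} is the order of vanishing at the vertex. Theorem~\ref{main} follows from the fact that every variety which is not of klt type carries a substitute for this valuation.

\begin{theorem}\label{valuation}
Let \(X=\Spec R\) be a normal complex affine variety which is not of klt type, and let \(0\ne f\in R\) vanish on \(Z(X)\). There is a real valuation \(v\) of \(\CC(X)/\CC\), non-negative on \(R\), such that \(v(f)=1\) and
\[
v(Pg)\ge v(g)\qquad\text{for all }P\in\DD(R),\ g\in\CC(X).
\]
\end{theorem}

We outline the proof. A nearly optimal anticanonical linear system defines a volume form on \(X_{\mathrm{reg}}\), which has infinite mass because \(X\) is not of klt type. Damping it by powers of \(|f|\) gives probability measures which concentrate where \(f\) is very small (Section~\ref{measures}). Yau's theorem turns them into K\"ahler metrics, and we show that the positive part of the Ricci curvature has a small potential (Section~\ref{metrics}). We then give each vector bundle a perturbed Hermitian--Einstein metric. For these metrics a differential operator is almost bounded as a linear form on jets, while the jet of a function is almost bounded by its value (Section~\ref{jets}). Hence \(|Pg|\) is almost bounded by \(|g|\) at most points, and \(v\) is a limit of such points (Section~\ref{conclusion}).

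\begin{remark}
We do not classify the admissible varieties of dimension at least three, and there the condition of Theorem~\ref{main} is not sufficient. The cone over a smooth cubic surface is klt but has no operator of negative degree \cite{Mal}.
\end{remark}

\subsection{Further context and connections}

\subsubsection{Ideals stable under differential operators}
Smith \cite{Smi} proved that an \(F\)-finite \(F\)-pure domain is simple over its ring of differential operators exactly when it is strongly \(F\)-regular. The point is that the test ideal of such a ring is stable under all operators. Theorem~\ref{valuation} gives a counterpart in characteristic zero, with no hypothesis in place of \(F\)-purity.

\begin{corollary}\label{ideal}
Let \(X=\Spec R\) be a normal complex affine variety. Every \(P\in\DD(R)\) preserves the ideal of each irreducible component of \(Z(X)\).
\end{corollary}

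This contains the conjecture of Mallory recorded in \cite[Conjecture~1.2]{Kim}, which concerns varieties of log canonical type for which \(R\) is a simple \(\DD(R)\)-module.

\subsubsection{Related methods}
Mallory's theorem rests on Miyaoka's generic semipositivity. Kim \cite{Kim}, adapting an argument of Xu and Zhuang, uses slopes to bound how far an operator on a klt singularity can lower the valuation of a Koll\'ar component. Our use of metrics with prescribed Ricci curvature, including their regularisation, is modelled on the analytic proofs of semistability of tangent sheaves, as in \cite{Gue}. The idea of controlling a Green operator by an auxiliary Monge--Amp\`ere equation is taken from \cite{GPS}. Lemma~\ref{fujita} is a variant of the special Fujita approximations conjectured by Li \cite{Li} and constructed by Trusiani \cite{Tru}.

\medskip
All varieties are over \(\CC\), and \(n=\dim X\).

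\section{Background}

We first fix notation for jets and recall an integrability criterion for klt type. We then state the analytic results that we use, and finish with a form of Fujita approximation.

\subsection{Differential operators and jets}
The ring \(\DD(R)\) commutes with localisation and with \'etale base change. If \(\Spec R\) is a smooth variety, then \(R\) is a simple \(\DD(R)\)-module.

For a vector bundle \(\EE\) on a smooth variety \(W\), write \(\JJ^k\EE\) for its bundle of \(k\)-jets and \(j^k\) for the universal operator. Put \(\JJ^k=\JJ^k\OO_W\). Operators of order at most \(k\) are linear forms on \(\JJ^k\). There are exact sequences
\[
0\to\Omega^1_W\otimes\EE\to\JJ^1\EE\to\EE\to0,\qquad
0\to\Sym^{k+1}\Omega^1_W\to\JJ^{k+1}\to\JJ^k\to0 .
\]
The map \(j^{k+1}g\mapsto j^1j^kg\) embeds the second sequence into the first, with \(\EE=\JJ^k\). On kernels it is the composite \(\Sym^{k+1}\Omega^1_W\to\Omega^1_W\otimes\Sym^k\Omega^1_W\to\Omega^1_W\otimes\JJ^k\), whose first arrow splits.

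\subsection{Varieties of klt type}\label{klt}
Let \(X\) be normal and affine, and let \(\sigma_1,\dots,\sigma_r\) generate \(H^0(X,-mK_X)\). Then
\[
\varpi_m=\Bigl(\sum|\sigma_i|^2\Bigr)^{-1/m}
\]
is a volume form on \(X_{\mathrm{reg}}\), well defined up to locally bounded factors on \(X\). Replacing \(m\) by a multiple can only decrease it, up to such factors. We use the following form of the criterion of \cite{dFH}.

\begin{lemma}\label{integrable}
For sufficiently divisible \(m\), the form \(\varpi_m\) has finite mass near each point of \(X\setminus Z(X)\). If for some \(m\ge2\) it has finite mass near each point of \(X\), then \(X\) is of klt type.
\end{lemma}

\begin{proof}
For a local section \(\sigma\) of \(-mK_X\), the pair \((X,\frac1m\operatorname{div}\sigma)\) is klt exactly when \(|\sigma|^{-2/m}\) has locally finite mass. Every klt boundary is locally of this form, and locally \(\varpi_m\le C|\sigma|^{-2/m}\). This proves the first statement. For the second, take for \(\sigma\) a general linear combination of the \(\sigma_i\), and apply Bertini's theorem on a log resolution.
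\end{proof}

\subsection{Analytic background}
We write \(dd^c=\frac{i}{2\pi}\partial\bar\partial\). A divisor \(\Gamma\) whose line bundle carries a smooth metric has curvature form \(\theta_\Gamma\) and canonical section \(s_\Gamma\), with \(\theta_\Gamma+dd^c\log|s_\Gamma|^2=[\Gamma]\). For a volume form \(\mu\) we put \(\Ric\mu=-dd^c\log\mu\).

Let \((Y,\omega)\) be compact K\"ahler. We write \(\tr=\tr_\omega\) on \((1,1)\)-forms and \(\Delta=\tr dd^c\). A Hermitian holomorphic bundle \((\EE,h)\) has normalised curvature \(\Theta_h\) and mean curvature \(\KK_h=\tr\Theta_h\), and \(\nabla\) is the \((1,0)\)-part of its Chern connection. Norms of linear maps are Hilbert--Schmidt norms. We need the following results.

\begin{enumerate}
\item[(A)] \cite{Yau,Kol}. Let \(\omega_0\) be a K\"ahler form on \(Y\). Every smooth positive volume form of mass \(\int\omega_0^n\) equals \(\omega^n\) for a K\"ahler form \(\omega=\omega_0+dd^c\varphi\). For \(q>1\), the oscillation of \(\varphi\) is bounded in terms of \(\omega_0\), \(q\) and the \(L^q\) norm of the density.
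\item[(B)] \cite{UY}, see \cite[Lemma~2.1]{LZZ}. For any Hermitian holomorphic bundle \((\EE,h_0)\) on \((Y,\omega)\) and any \(\lambda>0\), there is a smooth metric \(h\) with \(\KK_h+\lambda\log(h_0^{-1}h)=0\). (The usual constant term is removed by rescaling \(h\).)
\item[(C)] See \cite{GZ}. For a fixed smooth closed \((1,1)\)-form \(\theta\) and volume form \(dV\), there are \(a,C>0\) such that \(\int e^{-au}dV\le C\) for all \(\theta\)-psh \(u\) with \(\sup u=0\).
\item[(D)] The Ohsawa--Takegoshi theorem, as in \cite{Dem}. Let \(A\) be a positively curved Hermitian line bundle on a projective manifold \(W\). For every large \(p\) there is \(C\) with the following property. If \(L\) is a Hermitian line bundle, \(u\) is \(\theta_L\)-psh and \(u(w)>-\infty\), then some \(\sigma\in H^0(W,L+(p-1)A)\) has \(|\sigma(w)|^2=e^{u(w)}\) and \(\int|\sigma|^2e^{-u}dV\le C\).
\end{enumerate}

We also use three standard computations, see \cite{Kob}. First, a nonzero holomorphic section satisfies
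\begin{equation}\label{bochner}
\Delta|\sigma|^2=|\nabla\sigma|^2-\langle\KK_h\sigma,\sigma\rangle,\qquad
\Delta\log|\sigma|^2\ge-\langle\KK_h\sigma,\sigma\rangle/|\sigma|^2,
\end{equation}
the latter in the sense of distributions. Second, \(\int(|\Theta_h|^2-|\KK_h|^2)\,\omega^n\) depends only on \(\EE\) and \([\omega]\). Third, consider an extension of Hermitian bundles with a smooth splitting, whose second fundamental form is the \((0,1)\)-form \(\mathrm{II}\). The mean curvature of the orthogonal sum metric differs from the direct sum of the two mean curvatures by an endomorphism of norm at most
\begin{equation}\label{extension}
C(|\mathrm{II}|^2+|\bar\partial^*\mathrm{II}|),
\end{equation}
where \(C\) depends only on \(n\) and the ranks.

\begin{lemma}\label{gradient}
Let \(\sigma\ne0\) be a holomorphic section of \((\EE,h)\), and put \(u=\log|\sigma|^2\). Then
\[
\int\frac{|\nabla\sigma|^2}{|\sigma|^2(1+u^2)}\,\omega^n\le2\pi\int|\KK_h|\,\omega^n .
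\]
\end{lemma}

\begin{proof}
Let \(\chi'=\frac\pi2+\arctan\). Then \(\chi'\le\pi\), and both \(\chi'(y)\) and \(\chi''(y)\) are at least \(1/(2+2y^2)\). For \(u_t=\log(|\sigma|^2+t)\), equation \eqref{bochner} gives
\[
\Delta\chi(u_t)\ge\chi'(u_t)\Bigl(\frac{|\nabla\sigma|^2}{|\sigma|^2+t}-|\partial u_t|^2\Bigr)+\chi''(u_t)|\partial u_t|^2-\pi|\KK_h| .
\]
The bracket is non-negative. Integrate, let \(t\to0\), and apply Fatou's lemma.
\end{proof}

\subsection{Fujita approximation}
The volume function is differentiable on the big cone, and its derivative at a nef and big class \(\alpha\) is \(\gamma\mapsto n\alpha^{n-1}\cdot\gamma\) \cite{BFJ}. On a projective manifold, the section ring of the canonical divisor plus an ample \(\QQ\)-divisor is finitely generated \cite{BCHM}. These two theorems give the following lemma.

\begin{lemma}\label{fujita}
Let \(W\) be a projective manifold of dimension \(n\). Let \(M\) be a big divisor, \(A\) an ample divisor, and \(E\) an effective divisor with \(\vol(M+tE)=\vol(M)\) for all \(t\ge0\). Given \(\delta>0\) and a nonzero ideal sheaf \(\mathfrak a\), there are a log resolution \(\rho\colon Y\to W\) of \(\mathfrak a\), a rational number \(\tau\in[0,\delta]\), and a decomposition \(\rho^*(M+\tau A)\sim_\QQ\alpha+N\) with \(\alpha\) ample and \(N\) effective, such that
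\[
(K_{Y/W}+\rho^*E+N)\cdot\alpha^{n-1}\le\delta\,\alpha^n .
\]
\end{lemma}

\begin{proof}
We omit pullbacks, and write \(\vol'\) for the derivative at \(M\). Suppose that \(M_l\to M\), that \(\alpha_l\) are nef classes on models of \(W\) with \(M_l-\alpha_l\) effective, and that \(\alpha_l^n\to\vol(M)\). Then
\begin{equation}\label{derivative}
n\,\alpha_l^{n-1}\cdot\gamma\longrightarrow\vol'(\gamma)\qquad\text{for all }\gamma\in N^1(W).
\end{equation}
Indeed, for ample \(\gamma\) and \(t>0\) we have \(\vol(M_l\pm t\gamma)\ge\alpha_l^n\pm nt\,\alpha_l^{n-1}\cdot\gamma\), where the minus sign is Siu's inequality \cite[\S2.2]{Laz}. Let \(l\to\infty\), and then \(t\to0\).

Fix \(q>0\) with \(qA-K_W\) ample. For large \(l\) put \(\tau=q/l\). By Fujita's theorem \cite[\S11.4]{Laz}, on some smooth model \(M\sim_\QQ\alpha'+N'\) with \(\alpha'\) ample, \(N'\ge0\) and \(\alpha'^n\ge\vol(M)-l^{-2}\). Put \(\alpha_0=\alpha'+\tau A\). On this model, the relative canonical divisor plus \(l\alpha_0\) is the canonical divisor plus an ample \(\QQ\)-divisor. By finite generation there is a higher model \(Y\), which we take to be a log resolution of \(\mathfrak a\), on which
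\[
K_{Y/W}+l\alpha_0\sim_\QQ l\alpha+N'',
\]
with \(\alpha\) semiample and \(N''\) the asymptotic fixed part.

Since \(\alpha_0\) is semiample we have \(N''\le K_{Y/W}\), so \(\alpha-\alpha_0\) is effective. Adding \(N''\) to \(l\alpha\) does not change the volume, so \(N''\cdot\alpha^{n-1}=0\). Every effective divisor which is \(\QQ\)-linearly equivalent to \(K_{Y/W}+l(M+\tau A)\) contains \(K_{Y/W}\). Hence \(N=N'+(N''-K_{Y/W})/l\) is effective, and \(M+\tau A\sim_\QQ\alpha+N\). Using \eqref{derivative} for \(\alpha'\), we get
\[
\vol(M)+\tau\vol'(A)-o(\tau)\le\alpha_0^n\le\alpha^n\le\vol(M)+\tau\vol'(A)+o(\tau).
\]
Therefore \(K_{Y/W}\cdot\alpha^{n-1}=l(\alpha-\alpha_0)\cdot\alpha^{n-1}\le l(\alpha^n-\alpha_0^n)\to0\). By \eqref{derivative} for \(\alpha\), both \(E\cdot\alpha^{n-1}\) and \(N\cdot\alpha^{n-1}\) tend to zero, because \(\vol'(E)=0\) and \(\vol'(M)=n\vol(M)\). Fix \(l\) large, and make \(\alpha\) ample by moving a small effective \(\QQ\)-divisor into \(N\).
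\end{proof}

\section{The existence problem}

In this section we prove Theorem~\ref{valuation}, and then deduce Theorem~\ref{main} and Corollary~\ref{ideal}. Let \(X\) and \(f\) be as in Theorem~\ref{valuation}. Note that \(n\ge2\).

\subsection{Measures concentrating near \(f=0\)}\label{measures}
Choose a normal projective compactification \(\bar X\), and a base point free ample effective Cartier divisor \(H\) with support \(\bar X\setminus X\). Let \(\pi\colon W\to\bar X\) be a resolution by blow-ups over the singular locus, such that \(E=\pi^{-1}(\Sing\bar X)_{\mathrm{red}}\) is a divisor. We omit pullbacks from the notation. There is an ample divisor \(A=p_0H-F\), with \(F\ge0\) supported on \(E\). Fix \(p\) as in (D), with \(pA\) base point free.

Fix \(m_0\) as in the first part of Lemma~\ref{integrable}. Choose \(a_0\ge0\) such that \(\OO_{\bar X}(m_0(-K_{\bar X}+a_0H))\) is globally generated. Put
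\[
M_0=-K_W+E'+a_0H,
\]
where \(E'\) is a large multiple of \(E\). We take \(E'\) so large that along \(E\), the divisor \(-K_W+E'\) dominates the pullback of some Cartier divisor \(\ge-K_{\bar X}\). Then for \(l\ge1\) and \(i,j\ge0\),
\begin{equation}\label{sections}
H^0(W,\,lM_0+iH+jE)=H^0(\bar X,\,-lK_{\bar X}+(la_0+i)H).
\end{equation}

Choose \(d\) such that \(\bar f=f s_H^d\) is a section of \(dH\) vanishing along \(H\). Fix a volume form \(dV\) on \(W\), and compatible smooth metrics on all these divisors with \(\theta_H\ge0\) and \(\theta_A>0\). After scaling the metrics, the functions
\[
S=-\log|s_E|^2,\qquad T=-\log|\bar f|^2,\qquad U=-\log|s_H|^2
\]
are non-negative.

Let \(\beta_0=\frac1{m_0}\log\sum|\sigma_i|^2\), summed over a basis of \(H^0(W,m_0M_0)\). The base locus lies in \(E\), so \(\beta_0\ge-C_0(S+1)\) for some \(C_0\). Over \(X\), the form \(\Omega_0=e^{-\beta_0}|s_{E'}|^2dV\) agrees with \(\varpi_{m_0}\) up to locally bounded factors. So it is locally integrable away from \(\{\bar f=0\}\). Computing on a log resolution, we find \(\kappa,C_1>0\) with
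\[
\int e^{2\kappa S-C_1T}\,\Omega_0<\infty .
\]

Now let \(m\) be a large multiple of \(m_0\), and put \(M=M_0+2mH\). This divisor is big, and \(\vol(M+tE)=\vol(M)\) for \(t\ge0\) by \eqref{sections}. Let \(\beta=\frac1m\log\sum|\sigma_i|^2\), summed over a basis of \(H^0(W,mM+pA)\), and define
\[
\Omega=e^{-\beta}\,|s_{E'}|^2\,|s_F|^{-2p/m}\,|s_H|^{2m}\,dV .
\]
The constants \(\kappa,p,C_0,C_1\), and later \(C_2,C_*\), are independent of \(m\). A plain \(C\) may depend on \(m\) and on fixed objects on \(W\).

Sections of \(mM+pA\) restrict to sections of \(-mK_X\). So locally over \(X\), the form \(\Omega\) dominates a positive multiple of \(\varpi_m\). By Lemma~\ref{integrable}, \(\int\Omega=\infty\). On the other hand \(\beta\ge\beta_0-C\), so for large \(m\),
\begin{equation}\label{moment}
\Omega\le Ce^{CS}dV,\qquad\int e^{\kappa S+mU-C_1T}\,\Omega<\infty .
\end{equation}
Let \(c\in[0,C_1]\) be the infimum of those \(t\ge0\) with \(\int e^{-tT}\Omega<\infty\). For \(0<t\le1\) put
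\[
I(t)=\int e^{-(c+t)T}\Omega,\qquad\mu_t=I(t)^{-1}e^{-(c+t)T}\Omega .
\]
These are probability measures, and \(\mu_t\le C\Omega\).

\begin{lemma}\label{mu}
The following hold with \(C\) independent of \(t\).
\begin{enumerate}
\item \(\int T\,d\mu_t\ge1/(Ct)\) for small \(t\).
\item \(\int(\kappa S+mU)\,d\mu_t\le C_1\int T\,d\mu_t+C\).
\item For fixed \(\theta\), every \(\theta\)-psh \(u\) on \(W\) with \(\sup u=0\) has \(\int u^2d\mu_t\le C/t^2\).
\end{enumerate}
\end{lemma}

\begin{proof}
On a log resolution, \(e^{-(c+t)T}\Omega\) has local density comparable to \(\prod|z_i|^{2(a_i+tb_i-1)}\), where \(a_i,b_i\ge0\) and \(a_i+b_i>0\). Some \(a_i\) vanishes, by the definition of \(c\) and because \(\int\Omega=\infty\). So \(I(t)\) is comparable to \(t^{-r}\) for an integer \(r\ge1\).

For a large fixed \(j\) and small \(t\), we therefore have \(\int e^{-(j-1)tT}d\mu_t=I(jt)/I(t)\le\frac12\). Jensen's inequality gives (1). Applied to \eqref{moment}, it gives (2). For (3), the exponentials of
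\[
tT/2,\qquad\kappa S-C_1T,\qquad a|u|-CS
\]
have bounded \(\mu_t\)-integrals, by the estimate on \(I\), by \eqref{moment} and by (C). This bounds in turn the \(L^2\) norms of \(T\), \(S\) and \(u\) by \(C/t\).
\end{proof}

\subsection{K\"ahler metrics and their resolvents}\label{metrics}
Fix \(m\), and let \(0<\eps<1/m\). Apply Lemma~\ref{fujita} with \(\delta=\eps^2\), taking for \(\mathfrak a\) the product of the base ideal of \(mM+pA\) with \(\OO_W(-E-\operatorname{div}\bar f)\). We obtain \(Y\), \(\tau\), \(\alpha\) and \(N\). On \(Y\), the current \(\theta_M+\frac pm\theta_A+dd^c\beta\) is the sum of an effective divisor and a smooth form \(B\ge0\).

On \(Y\), the measure \(\mu_t\) is a smooth positive volume form times \(\prod_\Gamma|s_\Gamma|^{2e_\Gamma}\), where \(\Gamma\) runs over the components of a simple normal crossing divisor. All exponents satisfy \(e_\Gamma>-1\), and they are negative only for \(\Gamma\subset\rho^{-1}E\). Away from this divisor,
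\begin{equation}\label{ricci}
\Ric\mu_t=B-\bigl(a_0+m+pp_0/m-(c+t)d\bigr)\theta_H\le B,
\end{equation}
since \(m\) is large. For \(\eta>0\), replace each \(|s_\Gamma|^2\) by \(|s_\Gamma|^2+\eta\) and normalise, to get a smooth probability measure \(\mu_{t,\eta}\). As \(\eta\to0\), its density converges to that of \(\mu_t\) in \(L^q(Y)\) for some \(q>1\).

For a large real number \(\ell\), put
\[
\mu=\mu_{1/\ell,\eta},\qquad\mu'=\mu_{1,\eta},\qquad\nu=(1-\eps)\mu'+\eps\mu,\qquad\lambda=\eps^{-1/(2n)}/\ell .
\]
By (A) there is a K\"ahler form \(\omega\in\alpha\) with \(\omega^n=(\alpha^n)\nu\). Define
\[
G=(\lambda-\Delta)^{-1},\qquad\Pi=\lambda G .
\]
These operators act on distributions, preserve positivity, and are symmetric with respect to \(\nu\). They satisfy \(\Pi1=1\) and \(G\Delta=\Pi-1\).

From now on, estimates are asserted for \(\ell\) large in terms of \(\eps\), and for \(\eta\) small in terms of \(\eps\) and \(\ell\). Constants \(C\) are independent of \(\eps,\ell,\eta\), while \(C_\eps\) may depend on \(\eps\).

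\begin{definition}
A \emph{test density} is a function \(\psi\) on \(Y\) with \(0\le\psi\le1/\eps\) and \(\int\psi\,d\nu=1\). Put \(\|g\|=\sup_\psi\int|g|\psi\,d\nu\). A function \(g\), depending on \(\eps,\ell,\eta\), is \emph{small} if
\[
\limsup_{\eps\to0}\ \limsup_{\ell\to\infty}\ \limsup_{\eta\to0}\ \|g\|/\ell=0 .
\]
We write \(g\preceq g'\) if \(g\le g'+(C_*/m)S+(\text{small})\) almost everywhere, for some \(C_*\) independent of \(m\).
\end{definition}

The operator \(\Pi\) preserves test densities, so \(\|\Pi g\|\le\|g\|\). We also have
\[
\int|g|\,d\mu\le\|g\|\le\eps^{-1}\int|g|\,d\nu .
\]
The constants \(1/\lambda\) and \(C_\eps\log\ell\) are small. By Jensen's inequality,
\begin{equation}\label{logsmall}
\log(1+|g|)\text{ is small whenever }\int|g|\,d\nu\le C_\eps\ell .
\end{equation}
For an effective \(\QQ\)-divisor \(\Gamma\) on \(Y\), put \(g_\Gamma=G(\tr[\Gamma])\ge0\). Its \(\nu\)-integral is \(n\,\Gamma\cdot\alpha^{n-1}/(\lambda\alpha^n)\). By our choice of \(\delta\), the functions \(g_{K_{Y/W}}\), \(g_E\) and \(g_N\) are small.

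Define \(\Phi\) by
\[
\theta_M+\tau\theta_A+dd^c\Phi=\omega+[N],\qquad\sup\Phi=0 .
\]
It descends to a \((\theta_M+\theta_A)\)-psh function on \(W\). Every K\"ahler form in \(\alpha\) has such a \emph{normalised potential}, and the difference of any two is smooth on \(Y\).

The next lemma says that \(\Pi\) moves almost all mass out of the region where \(\mu\) dominates.

\begin{lemma}\label{escape}
Fix \(\theta\) on \(W\), and let \(u\) be \(\theta\)-psh with \(\sup u=0\), possibly depending on \(\eps,\ell,\eta\). Then \(\|u^2\|\le C\ell^2\), and \(\Pi|u|\) is small. In particular \(\Pi S\) is small.
\end{lemma}

\begin{proof}
Such functions form a bounded set in every \(L^q(Y)\) with \(q<\infty\). So Lemma~\ref{mu}(3) gives \(\int u^2d\mu\le C\ell^2\) and \(\int u^2d\mu'\le C\). A test density satisfies \(\psi\nu\le\mu+\mu'/\eps\). This proves the first claim, and hence also \(\|u\|\le C\ell\).

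Let \(\omega_1\in\alpha\) solve \(\omega_1^n=(\alpha^n)\mu\), and let \(\Phi_1\) be its normalised potential. By the arithmetic--geometric mean inequality,
\[
n(d\mu/d\nu)^{1/n}\le\tr\omega_1=n+\Delta(\Phi_1-\Phi).
\]
Since \(\Pi\Delta=\lambda(\Pi-1)\), we get \(\|\Pi((d\mu/d\nu)^{1/n})\|\le1+C\lambda\ell\le C\eps^{-1/(2n)}\). So the set \(\Sigma=\{d\mu/d\nu\ge1/(2\eps)\}\) has \(\|\Pi1_\Sigma\|\le C\eps^{1/(2n)}\).

Outside \(\Sigma\) we have \(\nu\le2\mu'\). For a test density \(\psi\), the Cauchy--Schwarz inequality on \(\Sigma\) now gives
\[
\int\psi\,\Pi|u|\,d\nu=\int|u|\,\Pi\psi\,d\nu
\le\|u^2\|^{1/2}\|\Pi1_\Sigma\|^{1/2}+\frac2\eps\int|u|\,d\mu'
\le C\eps^{1/(4n)}\ell+\frac C\eps .\qedhere
\]
\end{proof}

We can now bound the potential of the Ricci curvature. This is the step which uses that \(\beta\) comes from a complete linear system.

\begin{proposition}\label{potential}
We have
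\[
G(\tr\theta_A)+m\,G(\tr\theta_H)\le C_2S+(\text{small}).
\]
Moreover \(\Ric\omega\le\mathsf r\,\omega\) for a smooth function \(\mathsf r\ge0\) with \(G\mathsf r\preceq0\).
\end{proposition}

\begin{proof}
The quasi-psh function \(u_0=\beta_0+\log|s_F|^2\) satisfies \(u_0\ge-C_2(S+1)\) for some \(C_2\). For \(m\ge p_0\),
\[
\theta_A+m\theta_H\le\theta_M+dd^cu_0\le\omega+[N]+dd^c(u_0-\Phi).
\]
Take traces and apply \(G\). The right side becomes \(n/\lambda+g_N+\Pi(u_0-\Phi)+\Phi-u_0\). The first three terms are small and \(\Phi\le0\), which proves the first claim.

As \(m\tau\le1\), the function \(m\Phi\) is \(\theta_{mM+A}\)-psh. So (D) gives \(\Phi\le\beta+C\). The same argument, applied to
\[
B\le\omega+[N]+\tfrac pm\theta_A+dd^c(\beta-\Phi),
\]
now gives \(G(\tr B)\le\frac pmG(\tr\theta_A)+(\text{small})\preceq0\).

It remains to treat the regularisation. Fix a K\"ahler form \(\omega_0\in\alpha\). Put
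\[
\theta_{\Gamma,\eta}=\theta_\Gamma+dd^c\log(|s_\Gamma|^2+\eta),\qquad
z_\eta=\sum_\Gamma\frac{\eta}{|s_\Gamma|^2+\eta}.
\]
A direct computation gives \(\theta_{\Gamma,\eta}\ge-C_\eps z_\eta\omega_0\). The form \(\Ric\mu_{t,\eta}\) equals the smooth form in \eqref{ricci} minus \(\sum e_\Gamma\theta_{\Gamma,\eta}\). So, for large \(C_\eps\),
\[
\Ric\mu_{t,\eta}\le B+\chi,\qquad
\chi=\sum_{\Gamma\subset\rho^{-1}E}\theta_{\Gamma,\eta}+C_\eps z_\eta\omega_0\ge0 .
\]
By convexity of \(\log(e^x+e^y)\), the same bound holds for \(\Ric\omega=\Ric\nu\). Put \(\mathsf r=\tr(B+\chi)\).

For fixed \(\eps\) and \(\ell\), the potential of \(\omega\) relative to \(\omega_0\) has bounded oscillation as \(\eta\to0\), by (A). By the Chern--Levine--Nirenberg inequality, the integrals of \(\bigl|\log|s_\Gamma|\bigr|\) against \(\omega_0\wedge\omega^{n-1}\) then stay bounded. So the sets \(\{|s_\Gamma|^2\le\sqrt\eta\}\) have mass tending to zero, and \(\int z_\eta\,\omega_0\wedge\omega^{n-1}\to0\). Hence \(\int\tr\chi\,d\nu\le2n\delta\), and \(G(\tr\chi)\) is small.
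\end{proof}

\subsection{Metrics on jet bundles}\label{jets}
Let \((\EE,h_0)\) be a fixed Hermitian holomorphic bundle on \(W\). We call a metric \(h\) on its pullback to \(Y\) \emph{adapted} if
\[
\KK_h=-\lambda\xi,\qquad\text{where }\xi=\log(h_0^{-1}h).
\]
Adapted metrics exist by (B). Their duals, tensor products and exterior powers are adapted to the induced reference metrics.

\begin{lemma}\label{compare}
Let \(h\) be adapted, and let \((\EE',h')\) be a Hermitian holomorphic bundle on \(Y\) with \(\KK_{h'}\ge-\mathsf k\) for a continuous function \(\mathsf k\). If \(\sigma\colon\EE'\to\EE\) is a nonzero meromorphic map with poles bounded by \(\Gamma\), then
\[
\log|\sigma|^2_{h',h}\le\Pi\log|\sigma|^2_{h',h_0}+G\mathsf k+g_\Gamma .
\]
\end{lemma}

\begin{proof}
Call the two logarithms \(w\) and \(w_0\). We have \(|\sigma|^2_{h',h_0}=\langle e^{-\xi}\sigma,\sigma\rangle_{h',h}\). So Jensen's inequality gives \(\langle\xi\sigma,\sigma\rangle/|\sigma|^2\ge w-w_0\). By \eqref{bochner},
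\[
\Delta w\ge\lambda(w-w_0)-\mathsf k-\tr[\Gamma].
\]
Now apply \(G\).
\end{proof}

\begin{lemma}\label{adapted}
Adapted metrics have the following properties.
\begin{enumerate}
\item A fixed morphism of bundles on \(W\) has norm at most \(C\).
\item \(\Pi|\xi|\) is small, \(\int|\xi|^2d\nu\le C_\eps\ell^2\), and \(\int|\Theta_h|^2d\nu\le C_\eps\).
\item \(\log|s_E|_h^2\) is small, and \(-\log|s_H|_h^2\preceq U\).
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma~\ref{compare} to a section of a \(\Hom\) bundle, with \(\EE'\) trivial.

For (2), apply it to the identity maps of \(\EE\) and \(\EE^*\), with \(h'=h_0\). This gives \(|\xi|\le C+C\,G(\tr\theta_A)\). So \(\Pi|\xi|\) is small by Proposition~\ref{potential} and Lemma~\ref{escape}. Next, let \(\Phi_0\) be the normalised potential of \(\omega_0\). Then
\[
G(\tr\theta_A)\le C_\eps G(\tr\omega_0)=C_\eps\bigl(n/\lambda+(\Pi-1)(\Phi_0-\Phi)\bigr).
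\]
Since \(\Pi\) is a contraction of \(L^2(\nu)\), Lemma~\ref{escape} gives \(\int|\xi|^2d\nu\le C_\eps\ell^2\). Thus \(\int|\KK_h|^2d\nu\le C_\eps\). This differs from \(\int|\Theta_h|^2d\nu\) by a number depending only on \(\EE\) and \(\alpha\).

For (3), note that \(\xi=-G(\tr\theta)\) on a line bundle with reference curvature \(\theta\). Since \(\theta_E=[E]+dd^cS\), we get \(\log|s_E|_h^2=-\Pi S-g_E\). Likewise \(\log|s_H|_h^2=-U-G(\tr\theta_H)\), and Proposition~\ref{potential} applies.
\end{proof}

From now on, bundles from \(W\) carry adapted metrics unless another metric is indicated. An injection of vector bundles on \(W\) is called \emph{strict} if, at almost every point of \(Y\), it has a left inverse whose norm has logarithm \(\preceq0\). Strict surjections are defined in the same way, using right inverses.

\begin{proposition}\label{firstjet}
For every vector bundle \(\EE\) on \(W\), the surjection \(\JJ^1\EE\to\EE\) is strict. For every fixed nonzero rational section \(e\) of \(\EE\), we have \(\log|j^1e|^2\preceq\log|e|^2\).
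\end{proposition}

\begin{proof}
We compare the adapted metric on \(\JJ^1\EE\) with an explicit metric on the bundle \(\EE'\) of \(1\)-jets of \(\rho^*\EE\) on \(Y\).

\emph{Step 1: the explicit metric.} The Chern connection \(\nabla\) of \(h\) splits the sequence
\[
0\to\Omega^1_Y\otimes\EE\to\EE'\to\EE\to0
\]
smoothly. The second fundamental form \(\mathrm{II}\) is a constant multiple of \(\Theta_h\), so \(\int|\mathrm{II}|^2d\nu\le C_\eps\). Using the metrics \(\omega\) and \(h\), let \(\gamma\) be the smooth section of \(\Hom(\EE,\Omega^1_Y\otimes\EE)\) with
\[
(1+\bar\partial^*\bar\partial)\gamma=-\bar\partial^*\mathrm{II}.
\]
Changing the splitting by \(\gamma\) gives a connection \(\nabla'\) with \(|\nabla'-\nabla|=|\gamma|\), whose second fundamental form is \(\mathrm{II}'=\mathrm{II}+\bar\partial\gamma\). We have \(\bar\partial^*\mathrm{II}'=-\gamma\). Moreover \(\int(|\mathrm{II}'|^2+|\gamma|^2)\,d\nu\le C_\eps\), because \(\gamma\) minimises this integral.

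Define a metric \(h'\) on \(\EE'\) by
\[
|j^1e|^2_{h'}=|e|^2_h+\ell^{-2}|\nabla'e|^2_{\omega,h}.
\]
By \eqref{extension} we have \(\KK_{h'}\ge-\mathsf k\), where
\[
\mathsf k=\lambda|\xi|+\mathsf r+C\bigl(\ell^{-2}|\mathrm{II}'|^2+\ell^{-1}|\gamma|\bigr).
\]
The last summand has integral at most \(C_\eps/\ell\), so its image under \(G\) is small. By Lemma~\ref{adapted}(2) and Proposition~\ref{potential}, we conclude that \(G\mathsf k\preceq0\).

\emph{Step 2: the comparison.} Let \(\sigma\colon\EE'\to\rho^*\JJ^1\EE\) be the inverse of the natural map. Its poles are bounded by \(K_{Y/W}\). Let \(\nabla_0\) be the Chern connection of \(h_0\). Splitting \(\JJ^1\EE\) by \(\nabla_0\), we find
\begin{equation}\label{crude}
\log|\sigma|^2_{h',h_0}\le C+C|\xi|+2\log\ell+\log^+\tr_{\theta_A}\omega+2\log^+|\nabla'-\nabla_0|_{\omega,h}.
\end{equation}
We claim that the right side is at most \(C|\xi|+CS+(\text{small})\).

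For the trace term, use \(\tr_{\theta_A}\omega\le n(\tr\theta_A)^{n-1}\omega^n/\theta_A^n\). The function \(\log^+\tr\theta_A\) is small by \eqref{logsmall}. We have \(\mu_t\le Ce^{CS}dV\), and \(\log(\mu_{t,\eta}/\mu_t)\to0\) in every \(L^q(Y)\) with \(q<\infty\) as \(\eta\to0\). Hence \(\log^+(\omega^n/\theta_A^n)\le CS+(\text{small})\).

For the connection term, the identity \(\iota\colon(\EE,h_0)\to(\EE,h)\) has covariant derivative \(\nabla-\nabla_0\). Thus \(|\nabla-\nabla_0|_{\omega,h}\le Ce^{C|\xi|}|\nabla\iota|/|\iota|\). By Lemma~\ref{gradient}, Lemma~\ref{adapted}(2) and \eqref{logsmall}, the function \(\log^+(|\nabla\iota|/|\iota|)\) is small. So is \(\log^+|\gamma|\). This proves the claim.

It follows that \(\Pi\) sends the right side of \eqref{crude} to a small function. Lemma~\ref{compare} now gives
\[
\log|\sigma|^2_{h',h}\preceq0 .
\]

\emph{Step 3: conclusion.} The splitting \(\EE\to\EE'\) is an isometry for \(h\) and \(h'\). Composing it with \(\sigma\) shows that \(\JJ^1\EE\to\EE\) is strict.

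Write a rational section as \(e=\sigma_1/\sigma_2\), with \(\sigma_1\) and \(\sigma_2\) holomorphic sections of \(\EE\otimes\OO_W(qA)\) and \(\OO_W(qA)\). Use the fixed metric on \(A\). By Lemmas~\ref{escape} and~\ref{adapted}(2), we have \(\int\bigl|\log|\sigma_i|\bigr|\,d\nu\le C_\eps\ell\). Lemma~\ref{gradient} and \eqref{logsmall}, applied to each \(\sigma_i\), show that \(\log^+(|\nabla e|/|e|)\) is small. The same then holds for \(\nabla'\). So \(\log|j^1e|^2\preceq\log|j^1e|^2_{h'}\preceq\log|e|^2\).
\end{proof}

Higher jets are now handled by linear algebra.

\begin{proposition}\label{alljets}
For every \(k\ge0\) and every nonzero \(g\in\CC(X)\), we have \(\log|j^kg|^2\preceq\log|g|^2\).
\end{proposition}

\begin{proof}
We first list some formal properties. Strictness is preserved by composing injections and by tensoring with a bundle. By Lemma~\ref{adapted}(1), split injections are strict, the first factor of a strict injection is strict, and the last factor of a strict surjection is strict.

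Moreover, in an exact sequence \(0\to\EE_1\to\EE_2\to\EE_3\to0\) on \(W\), the injection is strict if and only if the surjection is. To see this, let \(a_i\) and \(b_j\) be their nonzero singular values. These are bounded above. The isomorphism \(\det\EE_1\otimes\det\EE_3\to\det\EE_2\) has norm \(\prod a_i/\prod b_j\), and this is bounded above and below by Lemma~\ref{adapted}(1). So all \(-\log a_i\) are \(\preceq0\) exactly when all \(-\log b_j\) are.

We show by induction that \(\Sym^k\Omega^1_W\to\JJ^k\) is strict. The case \(k=0\) is trivial. Assume it for \(k\), so that \(\Sym^{k+1}\Omega^1_W\to\Omega^1_W\otimes\JJ^k\) is strict. By Proposition~\ref{firstjet}, \(\Omega^1_W\otimes\JJ^k\to\JJ^1\JJ^k\) is also strict. The composite factors through \(\JJ^{k+1}\), which completes the induction.

Now consider
\[
\mathcal C=(\Omega^1_W\otimes\JJ^k)/\Sym^{k+1}\Omega^1_W\cong(\JJ^1\JJ^k)/\JJ^{k+1}.
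\]
The surjection \(\Omega^1_W\otimes\JJ^k\to\mathcal C\) is strict, and it factors through \(\JJ^1\JJ^k\). So \(\JJ^1\JJ^k\to\mathcal C\) is strict, and hence so is \(\JJ^{k+1}\to\JJ^1\JJ^k\). Together with Proposition~\ref{firstjet}, this gives
\[
\log|j^{k+1}g|^2\preceq\log|j^1j^kg|^2\preceq\log|j^kg|^2 .
\]
The statement follows by induction on \(k\).
\end{proof}

\subsection{The valuation}\label{conclusion}
The auxiliary metrics disappear from the next statement.

\begin{proposition}\label{average}
Let \(P\in\DD(R)\). There is \(C_P\), independent of \(m\), such that for every nonzero \(g\in\CC(X)\),
\[
\limsup_{t\to0}\ \frac{\int\log^+|Pg/g|^2\,d\mu_t}{\int T\,d\mu_t}\le\frac{C_P}{m}.
\]
\end{proposition}

\begin{proof}
Let \(k\) be the order of \(P\). The operator is regular on \(X_{\mathrm{reg}}=W\setminus(E\cup H)\). So for some \(q\), the product \(s_E^qs_H^qP\) is a morphism \(\JJ^k\to\OO_W(qE+qH)\). By Lemma~\ref{adapted}(1),
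\[
\log|Pg|^2+q\log|s_E|_h^2+q\log|s_H|_h^2\le C+\log|j^kg|^2 .
\]
Lemma~\ref{adapted}(3) and Proposition~\ref{alljets} then give
\[
\log^+|Pg/g|^2\le qU+(C_*/m)S+(\text{small}).
\]
Integrate against \(\mu\), divide by \(\ell\), and take the three limits in order. The measure \(\mu_{1/\ell}\) does not depend on \(\eps\). We obtain, as \(t\to0\),
\[
\int\log^+|Pg/g|^2\,d\mu_t\le\int\bigl(qU+(C_*/m)S\bigr)\,d\mu_t+o(1/t).
\]
By Lemma~\ref{mu}(1) and (2), we may take \(C_P=C_1(q+C_*/\kappa)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{valuation}]
Let \(\mathcal F\) be a finite set of pairs \((P,g)\) with \(P\in\DD(R)\) and \(0\ne g\in\CC(X)\), and let \(j\ge1\). Choose \(m\) large, and then \(t\) small. By Lemma~\ref{mu} and Proposition~\ref{average}, the function
\[
j+\frac{\kappa}{2C_1}S+jU+j\sum_{(P,g)\in\mathcal F}\log^+|Pg/g|^2
\]
has smaller \(\mu_t\)-integral than \(T\). So there is a point \(x=x(\mathcal F,j)\) of \(X_{\mathrm{reg}}\), away from the zeros and poles of \(f\) and of the functions \(g\), at which
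\[
T\ge j,\qquad S\le\frac{2C_1}{\kappa}T,\qquad U\le\frac Tj,\qquad
\log|Pg/g|^2\le\frac Tj\quad\text{for }(P,g)\in\mathcal F .
\]
Choose an ultrafilter on the directed set of pairs \((\mathcal F,j)\) which contains all tails. For \(g\in R\), define
\[
v(g)=\lim\frac{-\log|g(x)|^2}{T(x)} .
\]

Each \(g\in R\) satisfies \(\log|g|^2\le C(U+1)\), so \(v(g)\in[0,\infty]\). We have \(-\log|f|^2=T-dU\), so \(v(f)=1\). Clearly \(v(gg')=v(g)+v(g')\). Since \(T(x)\to\infty\), we also have \(v(g+g')\ge\min\{v(g),v(g')\}\), and \(v\) vanishes on \(\CC^*\). By construction \(v(Pg)\ge v(g)\).

It remains to show that the prime ideal \(\mathfrak p=\{v=\infty\}\) is zero. It is stable under \(\DD(R)\). If it were nonzero, it would be the unit ideal on every smooth affine open set, and so would contain the ideal of \(\Sing X\). But generators \(g_i\) of that ideal satisfy \(\sum|g_i|^2\ge e^{-C(S+U+1)}\), by the Nullstellensatz on \(W\). So some \(v(g_i)\) is finite, a contradiction.

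Thus \(v\) extends to a valuation of \(\CC(X)\), given by the same limit. The inequality \(v(Pg)\ge v(g)\) then holds for all \(g\in\CC(X)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let \(f\) vanish on the component \(Z_1\) of \(Z(X)\). Choose \(a\in R\) which vanishes on the other components, but not identically on \(Z_1\). Theorem~\ref{valuation} applies to \(\Spec R_a\) and \(f\). Let \(v\) be the resulting valuation, and note that \(\DD(R)\subset\DD(R_a)\).

If \eqref{BS} held, choose an integer \(j\ge0\) with \(b(j)\ne0\). Then
\[
j=v\bigl(P(j)f^{j+1}\bigr)\ge j+1,
\]
which is absurd. Similarly, \(v\) is bounded below on every finitely generated \(\DD(R)\)-submodule of \(R_f\), whereas \(v(f^{-j})=-j\).

If \(X\) is admissible, it follows that \(Z(X)\) is empty. Then \(X\) is of klt type by Lemma~\ref{integrable}, and it has rational singularities by \cite[Theorem~5.22]{KM}.
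\end{proof}

\begin{proof}[Proof of Corollary~\ref{ideal}]
Suppose that \(f\) vanishes on the component \(Z_1\) and \(Pf\) does not. In the previous proof, choose \(a\) divisible by \(Pf\). Then \(Pf\) is a unit of \(R_a\), so \(v(Pf)=0<v(f)\), a contradiction.
\end{proof}

\section{A remark on surfaces}

For surfaces the necessary condition of Theorem~\ref{main} is also sufficient. The argument for sufficiency is the averaging method of \cite{AHN}, applied \'etale locally.

\begin{proof}[Proof of Theorem~\ref{surfaces}]
A surface of klt type is klt, and so has quotient singularities \cite[Chapter~4]{KM}. One direction therefore follows from Theorem~\ref{main}.

Conversely, suppose that \(X=\Spec R\) has quotient singularities, and let \(0\ne f\in R\). There is a faithfully flat \'etale map \(R\to R'=\prod_iR_i^{G_i}\), where the finitely many \(R_i\) are smooth domains and the \(G_i\) are finite groups. Equation \eqref{BS} has a solution over each \(R_i\). Restricting the operator to invariants and composing with the Reynolds operator gives a solution over \(R_i^{G_i}\).

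Let \(b(s)\) be the product of the resulting polynomials. Since \(\DD(R')=R'\otimes_R\DD(R)\), the class of \(b(s)f^s\) in the \(R\)-module
\[
R_f[s]f^s\big/\DD(R)[s]f^{s+1}
\]
vanishes after tensoring with \(R'\). By faithful flatness it is zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHJ} J. \`Alvarez Montaner, D. J. Hern\'andez, J. Jeffries, L. N\'u\~nez-Betancourt, P. Teixeira and E. E. Witt, \emph{Bernstein's inequality and holonomicity for certain singular rings}, arXiv preprint (2021).

\bibitem{AHN} J. \`Alvarez Montaner, C. Huneke and L. N\'u\~nez-Betancourt, \emph{\(D\)-modules, Bernstein--Sato polynomials and \(F\)-invariants of direct summands}, Adv. Math. 321 (2017), 298--325.

\bibitem{AJN} J. \`Alvarez Montaner, J. Jeffries and L. N\'u\~nez-Betancourt, \emph{Bernstein--Sato polynomials in commutative algebra}, in Commutative Algebra, Springer, 2021, 1--76.

\bibitem{Ber} I. N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972), 273--285.

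\bibitem{BGG} I. N. Bernstein, I. M. Gelfand and S. I. Gelfand, \emph{Differential operators on a cubic cone}, Russian Math. Surveys 27 (1972), 169--174.

\bibitem{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009), 279--308.

\bibitem{dFH} T. de Fernex and C. D. Hacon, \emph{Singularities on normal varieties}, Compos. Math. 145 (2009), 393--414.

\bibitem{Dem} J.-P. Demailly, \emph{Analytic Methods in Algebraic Geometry}, International Press, 2012.

\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate Complex Monge--Amp\`ere Equations}, European Mathematical Society, 2017.

\bibitem{Gue} H. Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. 3 (2016), 508--542.

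\bibitem{GPS} B. Guo, D. H. Phong and J. Sturm, \emph{Green's functions and complex Monge--Amp\`ere equations}, J. Differential Geom. 127 (2024).

\bibitem{Kim} D. Kim, \emph{On constructibility of klt type varieties and simple \(D\)-module}, arXiv:2610.08334.

\bibitem{Kob} S. Kobayashi, \emph{Differential Geometry of Complex Vector Bundles}, Princeton University Press, 1987.

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.

\bibitem{Kol} S. Ko{\l}odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. 180 (1998), 69--117.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem{LZZ} Chao Li, C. Zhang and X. Zhang, \emph{Mean curvature positivity and rational connectedness}, arXiv:2112.00488.

\bibitem{Li} Chi Li, \emph{K-stability and Fujita approximation}, arXiv:2102.09457.

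\bibitem{Mal} D. Mallory, \emph{Bigness of the tangent bundle of del Pezzo surfaces and \(D\)-simplicity}, Algebra Number Theory 15 (2021); arXiv:2002.11010.

\bibitem{Smi} K. E. Smith, \emph{The \(D\)-module structure of \(F\)-split rings}, Math. Res. Lett. 2 (1995), 377--386.

\bibitem{Tru} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.

\bibitem{UY} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986), S257--S293.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

\end{thebibliography}

\end{document}
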